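\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Thr}{\mathbf{TH}_{n}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\eps}{\epsilon}
\newcommand{\pf}{\noindent{\bf Proof:} }
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\begin{document}

TITLE: The Free Boundary in the Thread Problem is Smooth Outside a Set of Co-Dimension Two.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

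ABSTRACT: Let $T$ be an $n$-dimensional current in $\R^{n+1},$ $n\geq3,$ which solves the $c$-Plateau problem, or which solves the thread problem and has non-stationary thread. We prove that the free boundary of $T$ is a smooth embedded $(n-1)$-dimensional submanifold outside a closed set of Hausdorff dimension at most $n-3.$ Nothing is assumed about the structure or the multiplicity of the free boundary. Along the way we prove that a co-dimension one area-minimizing current has a unique tangent cone at any point where its boundary is flat to order $1+\alpha.$ This includes a conjecture of Rosales on tangentially immersed boundaries.

\section{Introduction}

The purpose of this work is to prove a regularity theorem of Almgren type for the thread problem. In this problem one minimizes the area of a film $T$ whose boundary consists of a fixed wire $\Gamma$ and a movable thread $\Sigma=\partial T-\Gamma$ of prescribed mass. Ecker \cite{E89} formulated the problem for currents of any dimension. The $c$-Plateau problem of Rosales \cite{R16} penalizes the mass of the thread instead of prescribing it. Both are recalled in \S1.4.

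We first review what is known for $n$-dimensional films in $\R^{n+1}.$ Wherever $\Sigma$ is an embedded $C^{1,\alpha}$ submanifold with multiplicity, the film is described completely by Hardt and Simon \cite{HS79} and White \cite{W83}. The issue is therefore the regularity of $\Sigma.$ For $n=2$ the thread is a union of $C^{1,1}$ curves meeting tangentially \cite{E89}. This led Rosales \cite{R16} to study minimizers with tangentially immersed boundary in all dimensions, and he points out that for $n>2$ it is unknown whether threads have even this structure. The thread has bounded mean curvature, so Allard's theorem makes it regular on a dense open set. We know of no earlier bound on the dimension of the remaining set.

The thread has co-dimension two and may carry multiplicity. For area-minimizing currents of this kind the singular set has co-dimension two, by Almgren's theorem \cite{A00}. The thread is only almost minimizing, and almost minimizers can have very large singular sets \cite{GS23}. Moreover, the force which the film exerts on the thread is non-local and is not known to be continuous. Our main result is that Almgren's bound nevertheless holds:

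{\bf Theorem \ref{applications}:} \emph{Let $n\geq3.$ Suppose the $n$-dimensional current $T$ in $\R^{n+1}$ solves the $c$-Plateau problem, or solves the thread problem with a thread that is not stationary in $\R^{n+1}\setminus\spt\Gamma.$ Then away from $\spt\Gamma,$ and outside a relatively closed set of Hausdorff dimension at most $n-3,$ the thread is a smooth embedded submanifold with locally constant multiplicity. Near each point of this submanifold the support of $T$ is a single smooth hypersurface, with or without boundary.}

In the thread problem the non-stationarity hypothesis can be dropped for almost every value of the prescribed mass. The local form of the result is Theorem \ref{main}. Its proof rests on a theorem about area-minimizing currents with rough boundary:

{\bf Theorem \ref{unique}:} \emph{Let $n\geq2.$ Suppose $T$ is an $n$-dimensional area-minimizing current in $\R^{n+1},$ and $\partial T$ is $\alpha$-flat at a point (Definition \ref{flat}). Then $T$ has a unique tangent cone there, which its support approaches at a power rate. Outside a cusp, $T$ consists of exactly one smooth graph, with multiplicity, over each half-hyperplane of the cone.}

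A sum of $C^{1,\alpha}$ submanifolds which are tangent at a point, with the same orientation, is $\alpha$-flat there. Uniqueness of the tangent cone in that case is asked for in \S1.3 of \cite{R16} and conjectured in \S1.5 of \cite{R17}. It is proved in \cite{R17} when one tangent cone is a hyperplane with two multiplicities. For a single embedded boundary with multiplicity, in arbitrary co-dimension, see \cite{DNS21} for surfaces and \cite{F24} for points of least density.

\subsection{Pointwise Flat Boundaries}

A tangent cone at a flat boundary point is either an \emph{open book}, meaning a sum of half-hyperplanes (its \emph{pages}), or a \emph{two-sided} hyperplane. In the first case we describe the sheets of $T$ by their angle around the spine, a device from \cite{HS79}. The angle is nearly a harmonic function in two more dimensions, and its decay follows from Liouville's theorem. In the second case we give a short form of the blow-up argument of \cite{HS79},\cite{R17}. As in those works, a Hopf boundary point argument then shows that sheets tangent to the same page coincide.

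\subsection{Threads}

We divide the flat points of $\Sigma$ into \emph{slow} and \emph{fast} points, according to how quickly $\Sigma$ approaches a plane. This division follows Krummel and Wickramasekera \cite{KW23}. At slow points the film is negligible, and we blow up to Dirichlet minimizing multiple-valued functions using the approximation theorem of \cite{DSS18}.

Fast points are where Almgren's theory needs the center manifold. We use the film instead. Suppose the tangent cone of the film has two different pages. Then the film pulls the sheets of the thread apart, and their separation nearly minimizes a multiple-valued version of the unstable obstacle functional of Monneau and Weiss \cite{MW07}. Since zero does not minimize this functional, the sheets cannot have contact of high order, and a Weiss monotonicity formula gives the dimension bound.

Finally, we split $T$ into layers of multiplicity one, each of which is again a minimizer. Theorem \ref{unique} shows that the pages of a layer are all different. The previous paragraph therefore covers every fast point at which the boundary of a layer has multiplicity greater than one.

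\subsection{Future Work}

We do not know whether a non-stationary thread can have a singular set of dimension exactly $n-3.$ We also do not treat stationary threads. These include threads of the least possible mass, for which the bound $n-3$ is Almgren's theorem and is attained by complex varieties. For general stationary threads, the preprint \cite{O26} gives the bound $n-2.$

\subsection{Applications}

Let $\Gamma$ and $T$ be integer rectifiable currents of dimensions $n-1$ and $n$ in $\R^{n+1},$ with $\Gamma,T,\partial T$ of locally finite mass. Below, $U$ ranges over bounded open sets, and $S$ over integer rectifiable currents with $\spt(S-T)\subset U.$
\begin{itemize}
\item $T$ solves the \emph{thread problem} if $\M_U(T)\leq\M_U(S)$ whenever $\M_U(\partial S-\Gamma)=\M_U(\partial T-\Gamma).$
\item $T$ solves the \emph{$c$-Plateau problem}, $c>0,$ if $\partial T-\Gamma$ and $\Gamma$ have disjoint supports, and $T$ minimizes $\M_U(S)+c\,\M_U(\partial S)^{n/(n-1)}$ among the $S$ with this property.
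\end{itemize}
Theorem \ref{main} also applies directly, away from $\spt\Gamma,$ to minimizers of $\M(T)+\M(\partial T-\Gamma).$ These are the optimal decompositions of $\Gamma$ for the integral flat norm.

\subsection{Outline}

Notation and known results are collected in \S2. Theorem \ref{unique} is proved in \S3. Slow points are treated in \S4, fast points in \S5, and the main theorems in \S6. The appendix contains the lemmas on angle functions and multiple-valued functions; it is independent of \S3--6.

\section{Notation}

We use the standard theory of currents and varifolds from \cite{F69},\cite{S83}.

\begin{itemize}
\item We put $m=n-1$ and write $x=(z,w)\in\R^m\times\R^2.$ We let $L=\R^m\times\{0\}.$ Open balls in $\R^{n+1}$ and $\R^k$ are $B_r(x)$ and $B^k_r(x),$ with the center omitted if it is $0,$ and $\omega_k=|B^k_1|.$
\item For $v\in S^1$ the page $P_v=\{(z,\rho v):\rho>0\}$ is oriented so that $\partial\cur{P_v}=\cur L.$
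\item Currents are locally integral unless we are proving that they are. We write $\M(T),\mu_T,\Theta_T$ for mass, mass measure and density. The image of $T$ under $x\mapsto x/r$ is $T_r.$
\item Constants $C,c>0$ may depend on the current and the point under study, but not on the scale $r.$
\item We call $x$ a \emph{$d$-thick point} of a set $Z$ if there are dyadic radii $r_k\to0$ and $c>0$ with $\HH^d_\infty(Z\cap B_{r_k/4}(x))\geq cr_k^d.$ For any $Z$ and $d>0,$ $\HH^d$-almost every point of $Z$ is $d$-thick; see 2.10.19 of \cite{F69}.
\item Split $x=(x',x'')$ orthogonally, and let $\zeta(x')\in[0,1]$ be smooth. The \emph{squashing map} $\Phi(x)=(x',(1-\zeta^2)x'')$ satisfies $\|D\Phi\|^2\leq1+4|x''|^2|D\zeta|^2.$ So if $|x''||D\zeta|\leq1$ on $\spt T,$ then
\begin{equation}\label{squash}
\M(\Phi_\#T)\leq\M(T)+C\int|x''|^2|D\zeta|^2\,d\mu_T.
\end{equation}
\end{itemize}

We need the following facts on $n$-dimensional area-minimizing currents in $\R^{n+1}.$

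\begin{enumerate}
\item[(F1)] A sequence with locally bounded masses and boundary masses subconverges to an area-minimizing current, and the mass measures converge (34.5 of \cite{S83}).
\item[(F2)] Suppose the currents have no boundary in a ball, and converge there to a multiple of a hyperplane. Then in smaller balls they are eventually sums of equally oriented smooth graphs, pairwise equal or disjoint, which converge smoothly (\S24 and \S37 of \cite{S83}).
\item[(F3)] The first variation satisfies $|\delta T(X)|\leq\int|X\wedge\vec{\partial T}|\,d\mu_{\partial T}$ (Lemma 3.1 of \cite{B77}).
\item[(F4)] An area-minimizing cone with boundary $Q\cur L,$ $Q\geq1,$ is either an open book $\sum_{k=1}^Q\cur{P_{v_k}},$ with repetitions allowed, or a two-sided cone $(Q+q)\cur{P_v}-q\cur{P_{-v}}$ with $q\geq1.$ The densities are $Q/2$ and $Q/2+q.$ This follows from \cite{B77},\cite{HS79},\cite{W83}; see Lemma 3.2 of \cite{R16}.
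\item[(F5)] Suppose $\partial T$ is a positive multiple of an oriented $C^{1,\alpha}$ submanifold, $0<\alpha<1.$ Locally along it, $T$ is either a positive integer combination of $C^{1,\alpha}$ hypersurfaces bounded by it, with disjoint interiors, or a smooth hypersurface with positive multiplicities on both sides of it (\cite{HS79},\cite{W83}).
\end{enumerate}

For $Q$-valued functions and their graphs we follow \cite{DS11},\cite{DS15}.

\begin{itemize}
\item $\mathcal A_Q$ is the space of unordered $Q$-tuples $a=\sum\cur{a_i}$ in $\R^2,$ with metric $\GG,$ and $|a|=\GG(a,Q\cur0).$ We write $\bar a=\frac1Q\sum a_i$ and $\mathring a=\sum\cur{a_i-\bar a}.$ Thus $|Du|^2=Q|D\bar u|^2+|D\mathring u|^2.$ We say $u$ is \emph{average-free} if $\bar u=0.$
\item The graph of a Lipschitz $f$ is $\G_f.$ If $\Lip f\leq1,$ its mass is $\int Q+\frac12|Df|^2+O(|Df|^4).$
\item With Almgren's bi-Lipschitz embedding $\boldsymbol\xi$ and Lipschitz retraction $\boldsymbol\rho,$ put $[v,u]_\chi=\boldsymbol\xi^{-1}\boldsymbol\rho(\chi\boldsymbol\xi(v)+(1-\chi)\boldsymbol\xi(u)).$ If $\Lip f,\Lip g\leq1$ on a ball, the homotopy $[g,f]_t$ gives a current $R$ over that ball with
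\begin{equation}\label{homotopy}
\partial R=\G_g-\G_f,\qquad\M(R)\leq C\int\GG(f,g).
\end{equation}
It lies over the closure of $\{f\neq g\},$ in the region $|w|\leq C\sup(|f|+|g|).$
\item For $b\in(\R^2)^Q,$ with the maximum taken over permutations,
$$\Psi_b(a)=\max_\sigma\sum_ka_{\sigma(k)}\cdot b_k,\qquad J_b(u)=\int\tfrac12|Du|^2-\Psi_b(u).$$
\item In any dimension, $\psi(x)=(1-|x|^2)_+^3$ and $\phi(x)=\frac18(1-|x|^2)_+^4.$ Note that $D\phi=-\psi x.$
\end{itemize}

\section{Pointwise Flat Boundary}

In this section $n\geq2,$ and $T$ is area-minimizing in a neighborhood of $0.$

\begin{definition}\label{flat}
Let $\alpha\in(0,1].$ We say $\partial T$ is \emph{$\alpha$-flat} at $0$ if, after a rotation, $\partial T_r\to Q\cur L$ as $r\to0$ for some $Q\geq1,$ and the following hold for all small $r$:
\begin{enumerate}
\item[(a)] $|w|\leq Cr^{1+\alpha}$ on $\spt\partial T\cap B_r.$
\item[(b)] If $p\in L,$ $|p|\leq r$ and $r^{1+\alpha}\leq s\leq r,$ then
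$$\mu_{\partial T}(B_s(p))\leq Cs^m,\qquad\int_{B_s(p)}|T_x\partial T-L|\,d\mu_{\partial T}\leq Cr^{1+\alpha}s^{m-1}.$$
\end{enumerate}
\end{definition}

Here planes are identified with their orthogonal projections. For a finite sum of $C^{1,\alpha}$ submanifolds tangent to $L$ at $0,$ the last integrand is at most $Cr^\alpha,$ so (a) and (b) hold. For the rest of this section we assume that $\partial T$ is $\alpha$-flat at $0.$

By (F3), the boundary term in the derivative of $s^{-n}\mu_T(B_s(p))$ is bounded by
$$s^{-n-1}\int_{B_s(p)}|(x-p)\wedge\vec{\partial T}|\,d\mu_{\partial T}\leq Cs^{-2}\max\{|p|,s\}^{1+\alpha}$$
for $p\in L$ and $s\geq|p|^{1+\alpha}.$ Hence for such $p,s$ and small $R\geq\max\{|p|,s\},$
\begin{equation}\label{mono}
s^{-n}\mu_T(B_s(p))\leq R^{-n}\mu_T(B_R(p))+C(|p|^{1+\alpha}/s+R^\alpha).
\end{equation}
The density $\Theta_T(0)$ exists. For a suitable $C_1,$ the function $\Xi(r)=r^{-n}\mu_T(B_r)-\omega_n\Theta_T(0)+C_1r^\alpha$ is non-negative and satisfies
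\begin{equation}\label{gap}
\Xi(r)-\Xi(s)\geq\int_{B_r\setminus B_s}\frac{|x\cdot N|^2}{|x|^{n+2}}\,d\mu_T\qquad(s<r),
\end{equation}
where $N$ is the unit normal of $T.$ So tangent cones exist, and they are as in (F4). Since they have the same density, either all are open books or all are two-sided with the same $q.$

\begin{lemma}\label{book}
Suppose $\Theta_T(0)=Q/2.$ There are $K,r_0$ so that in $B_{r_0}\cap\{|w|>K|z|^{1+\alpha}\},$ $T$ is the sum of $Q$ smooth hypersurfaces $w=\rho e^{i\theta_k(z,\rho)},$ oriented as pages. There are constants $\theta_k^0$ so that, for small $x$ in this region and $\rho=|w|,$
\begin{equation}\label{angledecay}
|\theta_k-\theta_k^0|+\rho|D\theta_k|\leq C(|x|^{1+\alpha}/\rho)^{9/10}.
\end{equation}
\end{lemma}

\pf Take any $(z_j,\rho_j)\to0$ with $\rho_j>0$ and $|z_j|^{1+\alpha}/\rho_j\to0.$ Dilate $T$ about $(z_j,0)$ by $1/\rho_j.$ By Definition \ref{flat} and the constancy theorem, the boundaries converge to $Q\cur L$ with locally bounded mass. By \eqref{mono} and (F1), the currents subconverge to a minimizer whose mass ratios about $0$ are all at most $Q/2.$ Its density at $0$ is at least $Q/2$ by (F4). So it is a cone, by monotonicity, and hence an open book.

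Now (F2) shows that, for $K$ large and $r_0$ small, $T$ has the stated form locally over
$$\Omega=\{(z,\rho):\rho>K|z|^{1+\alpha},\ |(z,\rho)|<r_0\},$$
with sheets that are equal or disjoint. Moreover $\rho|D\theta_k|\leq\eps_0,$ the constant of Lemma \ref{angle}. As $\Omega$ is convex, the $\theta_k$ are defined on all of $\Omega.$

Let $(z,\rho)\in\Omega$ have norm $r\leq r_0/4,$ and let $(z',\rho')\notin\Omega.$ Their hyperbolic distance $d$ satisfies
$$2\cosh d=\frac{|z-z'|^2+\rho^2+\rho'^2}{\rho\rho'}\geq\frac{c\rho}{r^{1+\alpha}}.$$
Indeed, the quotient is at least $c/\rho$ if $|(z',\rho')|\geq r_0.$ Otherwise $\rho'\leq K|z'|^{1+\alpha},$ and the quotient is at least $\rho/\rho'$ if $|z'|\leq2r,$ and at least $cr^{1-\alpha}/\rho$ if $|z'|>2r.$ Lemma \ref{angle} now gives the gradient bound in \eqref{angledecay}. Integrating along $z=0$ gives the limit $\theta^0_k.$ Integrating from $(z,\rho)$ to $(z,r),$ and then to $(0,r),$ gives the rest. $\square$

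\begin{lemma}\label{twosided}
Suppose $\Theta_T(0)=Q/2+q$ with $q\geq1.$ Then $T$ has a unique tangent cone $\C$ at $0,$ and $\dist(x,\spt\C)\leq C|x|^{1+\beta}$ on $\spt T$ near $0,$ for some $\beta>0.$
\end{lemma}

\pf Let $E(r)$ be the minimum of $\int_{B_1}\dist(x,\pi)^2\,d\mu_{T_r}$ over hyperplanes $\pi\supset L.$ Then $E(r)\to0.$ Put $\eps^2=E(r)+r^{\alpha/2}.$ Choose coordinates $w=(y,t)$ so that the optimal hyperplane is $\{t=0\}$ and $T_r$ is close to $\C_0=(Q+q)\cur{P_{(1,0)}}-q\cur{P_{(-1,0)}}.$ Cylinders over $\{t=0\}$ are understood to be cut off at $|t|=1/10.$

\emph{Step 1: basic estimates.} The function $(|t|-Cr^\alpha)_+^2$ is subharmonic on $T_r$ and vanishes near $\spt\partial T_r.$ The mean value inequality gives
\begin{equation}\label{sup}
|t|\leq C\eps\quad\text{on }\spt T_r\cap B_{7/8}.
\end{equation}
Add to $T_r$ the current swept out by $\partial T_r$ under the homotopy $(z,sw),$ $0\leq s\leq1.$ This current has mass at most $Cr^\alpha=o(\eps^2),$ and lies in $\{|w|\leq Cr^\alpha\}.$ The result $T'$ has boundary $Q\cur L$ in $B_1$ and minimizes mass up to an error $o(\eps^2).$ Its projection to $\{t=0\}$ is $\C_0.$ Squash $T'$ onto this hyperplane over $B^n_{4/5}.$ Writing $N=(N_z,N_y,N_t)$ for the normal of $T',$ with the sign for which $N_t=1$ on $\C_0,$ we get from \eqref{squash}
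\begin{equation}\label{cacc}
\int_{B^n_{4/5}\times\R}(1-N_t)\,d\mu_{T'}=\mu_{T'}(B^n_{4/5}\times\R)-\mu_{\C_0}(B_{4/5})\leq C\eps^2.
\end{equation}
In particular $\Xi(r/2)\leq C\eps^2.$

\emph{Step 2: there is an integer $k$ so that for all small $r$}
\begin{equation}\label{step}
E(r/2)\leq\tfrac12\eps^2+k\big(\Xi(r)-\Xi(2^{-k}r)\big).
\end{equation}
Otherwise this fails for each $k$ at some radius $r_k,$ with $r_k\to0.$ As $E(r/2)\leq CE(r),$ we get $\Xi(r_k)-\Xi(2^{-k}r_k)=o(\eps^2).$ By (F2), over compact subsets of $B^n_{3/4}\cap\{\pm y>0\}$ the current $T_{r_k}$ is a sum of ordered graphs $u_i^\pm,$ with $Q+q$ on the positive side and $q$ on the negative side. Along a subsequence, $u_i^\pm/\eps$ converges to a bounded harmonic function $v_i^\pm$ of finite energy. By \eqref{gap}, each $v_i^\pm$ is homogeneous of degree one.

A non-negative harmonic function of degree one on a half-space is a multiple of $|y|.$ Applying this to differences, all $v_i^+$ have the same trace $a^+$ on $\{y=0\},$ and all $v_i^-$ have the same trace $a^-.$ Let $\varphi\in C_c^\infty(B^n_{3/4})$ and $j\in\{1,2\}.$ The form $\varphi\,(t/\eps)^jdz_1\wedge\dots\wedge dz_m$ vanishes on $L,$ so
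$$\int\Big(\partial_y\varphi\,(t/\eps)^jN_t-j\varphi\,(t/\eps)^{j-1}N_y/\eps\Big)d\mu_{T'}=0.$$
By \eqref{sup} and \eqref{cacc}, the region $|y|<\tau$ contributes at most $C\sqrt\tau+o(1).$ In the limit, $\sum_{i,\pm}\int\partial_y(\varphi\,(v_i^\pm)^j)=0.$ This says that $(Q+q)(a^+)^j=q(a^-)^j$ for $j=1,2,$ and so $a^\pm=0.$ By odd reflection, $v_i^\pm=c_i^\pm y.$

We next show that the slopes agree. Fix $i,l,$ and let $v$ equal $c_i^+y$ for $y>0$ and $c_l^-y$ for $y<0.$ Squash $T'$ using a function $\zeta$ equal to $1$ on $\{|z|\leq\frac12,|y|\leq\tau\},$ supported in $\{|z|<\frac35,|y|<2\tau\},$ and with $|D\zeta|\leq C/\tau.$ By \eqref{squash}, \eqref{sup} and the form of $v^\pm_i,$ this costs at most $(C\tau+o(1))\eps^2.$ Over $B^n_{1/2}$ the new current is a sum of graphs which vanish near $L.$ Thus $(1-\zeta^2)u_i^+$ and $(1-\zeta^2)u_l^-$ join to one graph, to which we may add $\eps\varphi$ for any $\varphi\in C_c^\infty(B^n_{1/2}).$ Use the almost minimality of $T',$ let $k\to\infty,$ and then let $\tau\to0.$ We get $\int|Dv|^2\leq\int|D(v+\varphi)|^2.$ So $v$ is harmonic, and $c_i^+=c_l^-.$

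Let $c_0$ be the common slope. Comparing with the hyperplane $t=\eps c_0y$ and using \eqref{sup} gives $E(r_k/2)=o(\eps^2).$ This contradicts the failure of \eqref{step}.

\emph{Step 3: iteration.} Let $S_J=\sum_{j\geq J}E(2^{-j}).$ Sum \eqref{step} over $r=2^{-j}$ for $J<j\leq J',$ use $\Xi(r/2)\leq C\eps^2$ at $r=2^{-J},$ and let $J'\to\infty.$ We find that $S_J$ is finite and
$$S_{J+2}\leq C(S_J-S_{J+2})+C2^{-J\alpha/2}.$$
Hence $E(r)\leq Cr^{2\beta}$ for some $\beta\in(0,\alpha/4].$ The optimal hyperplanes at scales $r$ and $r/2$ differ by at most $CE(r)^{1/2},$ so they converge at the rate $r^\beta.$ Now \eqref{sup} gives the distance bound. Only two cones in (F4) have the limiting support and the given density. The set of tangent cones is connected, so it has one element. $\square$

\begin{theorem}\label{unique}
Let $T$ be area-minimizing near $0,$ with $\partial T$ $\alpha$-flat at $0.$ Then $T$ has a unique tangent cone $\C$ at $0,$ and there are $\beta,c>0$ so that:
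\begin{enumerate}
\item[(a)] $\dist(x,\spt\C)\leq C|x|^{1+\beta}$ for $x\in\spt T$ near $0.$
\item[(b)] Let $P$ be a page of $\spt\C,$ and choose $w=(y,t)$ so that $P=\{t=0,\,y>0\}.$ Near $0,$ in the region $\{y>|z|^{1+\beta/2},\ |t|<cy\},$ the current $T$ is one smooth graph over $P,$ with the multiplicity and orientation that $P$ has in $\C.$
\end{enumerate}
\end{theorem}

\pf Uniqueness and (a) follow from Lemmas \ref{book} and \ref{twosided}, with $\beta\leq\alpha.$

Write $x'=(z,y),$ and let $\mathcal D=\{y>|z|^{1+\beta/2},\ |x'|<r_1\}$ with $r_1$ small. In $\mathcal D$ we have $|x'|^{1+\beta}\leq Cy^{1+\beta/3}.$ For $x'\in\mathcal D$ and $c$ small, the ball $B_{4cy}((x',0))$ misses $\spt\partial T.$ It has bounded mass ratio by \eqref{mono}, and meets $\spt T$ only where $|t|\leq Cy^{1+\beta/3}.$ By (F1), (F2) and interior estimates, $T$ is a sum of ordered graphs over $\mathcal D$ in the stated region, each satisfying
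$$|u|+y|Du|+y^2|D^2u|\leq Cy^{1+\beta/3}.$$
Their total multiplicity is locally constant, so it is that of $P.$

Suppose two of the graphs differ. Their difference $v>0$ solves $\mathcal Lv=a_{ij}D_{ij}v+b_iD_iv=0,$ where $a_{ij}\to\delta_{ij}$ at $0$ and $|b_i|\leq Cy^{\beta/3-1}.$ Let
$$\varphi=y+y^{1+\beta/4}-2|x'|^{1+\beta/2}.$$
Near $0$ we have $\mathcal L\varphi\geq cy^{\beta/4-1}-Cy^{\beta/3-1}>0$ in $\mathcal D,$ and $\varphi<0$ on $\partial\mathcal D\setminus\{0\}.$ For small $r_2$ the set $\{\varphi\geq0\}\cap\overline{\mathcal D}\cap\partial B^n_{r_2}$ is thus a compact subset of $\mathcal D.$ The maximum principle gives $v\geq c\varphi$ in $\mathcal D\cap B^n_{r_2}.$ Along $z=0$ this contradicts $v\leq Cy^{1+\beta/3}.$ $\square$

\section{Threads and Their Slow Points}

From now on $n\geq3.$ The quadratic term in the next definition accounts for the mass constraint.

\begin{definition}\label{class}
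Let $U\subset\R^{n+1}$ be an open ball. We let $\Thr(U)$ be the set of $n$-dimensional currents $T$ in $U,$ with $\M(T)+\M(\partial T)<\infty,$ for which there is $\Lambda\geq0$ with $\Lambda\M(\partial T)\leq\frac14$ and
\begin{equation}\label{min}
\M(T)\leq\M(S)+\ell+\Lambda\ell^2,\qquad\ell=\M(\partial S)-\M(\partial T),
\end{equation}
whenever $\spt(S-T)$ is a compact subset of $U.$
\end{definition}

In \S4 and \S5 we fix $T\in\Thr(U)$ and put $\Sigma=\partial T.$ Taking $\ell=0$ shows that $T$ is area-minimizing. The function $\ell+\Lambda\ell^2$ has derivative at least $\frac12$ for $\ell\geq-\M(\Sigma).$ Taking $S=T+R$ therefore gives
\begin{equation}\label{omega}
\M(\Sigma)\leq\M(\Sigma+\partial R)+2\M(R).
\end{equation}
For $\Sigma_r$ the factor $2$ becomes $2r.$

We list the standard consequences. The mean curvature vector $\vec H$ of $\Sigma$ is normal and bounded by $2.$ The monotonicity formula holds, the density is upper semicontinuous, and $cs^m\leq\mu_\Sigma(B_s(x))\leq Cs^m$ locally uniformly on $\spt\Sigma.$ Blow-ups subconverge, together with their mass measures, to area-minimizing cones without boundary. Such a cone is a plane with multiplicity if its spine has dimension at least $m-1.$

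Let $\FF_Q$ be the set of points where some tangent cone of $\Sigma$ is a plane of multiplicity $Q\geq1.$ By Almgren's stratification (see \cite{W97}),
\begin{equation}\label{strat}
\dim\Big(\spt\Sigma\setminus\bigcup_Q\FF_Q\Big)\leq m-2.
\end{equation}

\begin{lemma}\label{approx}
There is $\gamma=\gamma(n,Q)\in(0,\frac1{20}]$ with the following property. Let $0\in\FF_Q,$ let $r,\eps$ be small, and suppose that after a rotation
$$r^2+\int_{B_{64}}|w|^2\,d\mu_{\Sigma_r}\leq C\eps^2.$$
Then $|w|\leq C\eps$ on $\spt\Sigma_r\cap B_{32}.$ For the part of $\Sigma_r$ in this ball, with $L$ suitably oriented, the following hold.
\begin{enumerate}
\item[(a)] There are $f:B_4^m\to\mathcal A_Q$ and $K\subset B_4^m$ with $\Sigma_r=\G_f$ over $K,$
\begin{equation}\label{adm}
\sup|f|\leq C\eps,\qquad\Lip f\leq C\eps^\gamma,\qquad\int|Df|^2\leq C\eps^2,
\end{equation}
and $|B_4^m\setminus K|+\M\big((\Sigma_r-\G_f)\res(B^m_4\times\R^2)\big)\leq C\eps^{2+\gamma}.$
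\item[(b)] Call $g$ \emph{admissible} if $g=f$ outside $B^m_3$ and $g$ satisfies \eqref{adm}, possibly with a larger fixed constant. For such $g,$
\begin{equation}\label{threadcost}
\M(\Sigma_r+\G_g-\G_f)-\M(\Sigma_r)\leq\frac12\int(|Dg|^2-|Df|^2)+C\eps^{2+\gamma},
\end{equation}
\begin{equation}\label{dirmin}
\int|Df|^2\leq\int|Dg|^2+C(\eps^{2+\gamma}+r\eps).
\end{equation}
\item[(c)] If $p=(p',p'')\in B_1$ and $\Theta_{\Sigma_r}(p)\geq Q,$ then for $\eps^{\gamma/m}\leq t\leq\frac12$
$$t^{1-m}\int_{\partial B^m_t(p')}\GG(f,Q\cur{p''})^2\leq C\eps^2t^2\log(1/t).$$
\end{enumerate}
\end{lemma}

\pf The function $|w|+Cr|x|^2$ is subharmonic on $\Sigma_r,$ which gives the height bound. Since $\Sigma_r$ is close to a tangent cone of density $Q,$ its projection to $L$ has multiplicity $Q.$ Squash $\Sigma_r$ onto $L$ over $B^m_{17}.$ The homotopy has mass at most $C\eps,$ so \eqref{squash} and \eqref{omega} give
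$$E:=\mu_{\Sigma_r}(B^m_{16}\times\R^2)-Q|B^m_{16}|\leq C\eps^2.$$
Theorem 1.4 of \cite{DSS18} applies, in every dimension, to a current of small cylindrical excess $E$ which satisfies \eqref{omega} with a factor $\Omega$; here $\Omega=2r.$ It gives $\beta_0(n,Q)>0$ and $f,K$ with $\Sigma_r=\G_f$ over $K,$ with $\Lip f\leq CE^{\beta_0},$ with the oscillation of $f$ bounded by a multiple of the height, and with
$$|B^m_4\setminus K|+\Big|\mu_{\Sigma_r}(B^m_4\times\R^2)-Q|B_4^m|-\frac12\int|Df|^2\Big|\leq CE^{\beta_0}(E+\Omega^2).$$
Put $\gamma=\min\{2\beta_0,\frac1{20}\}.$ The expansion of the mass of a graph gives (a) and \eqref{threadcost}. Then \eqref{dirmin} follows from \eqref{homotopy} and \eqref{omega}.

For (c), let $\perp$ denote the component normal to $\Sigma_r.$ The monotonicity formula gives
$$\int_{B_2(p)}\frac{|(x-p)^\perp|^2}{|x-p|^{m+2}}\,d\mu_{\Sigma_r}\leq CE+Cr\int_{B_2(p)}\frac{|(x-p)^\perp|}{|x-p|^m}\,d\mu_{\Sigma_r}.$$
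By Cauchy--Schwarz the left side is at most $C\eps^2.$ Let $t=|z-p'|\in[t_0,1],$ where $t_0=\eps^{\gamma/m}.$ At almost every $x=(z,f_i(z))$ with $z\in K$ we have $|x-p|\leq Ct$ and $|f_i-p''-t\partial_tf_i|\leq2|(x-p)^\perp|.$ Off $K$ we use $|f_i-p''-t\partial_tf_i|\leq Ct$ and $t_0^{-m}|B^m_4\setminus K|\leq C\eps^2.$ So $\varphi=\GG(f,Q\cur{p''})$ satisfies the Hardt--Simon inequality
$$\int_{\{t_0<t<1\}}t^{2-m}|\partial_t(\varphi/t)|^2\,dz\leq C\eps^2.$$
Integrate along rays from $t=1,$ where $\varphi\leq C\eps,$ and apply Cauchy--Schwarz. $\square$

\begin{definition}
Let $0\in\FF_Q$ and $\delta=\gamma/(100m).$ With the minimum over $m$-dimensional subspaces $\pi,$ put
$$e(r)=\min_\pi\int\psi(x)\dist(x,\pi)^2\,d\mu_{\Sigma_r}.$$
We say $0$ is \emph{fast} if $e(r)\leq Cr^{2-2\delta}$ for all small $r,$ and \emph{slow} otherwise. Other points of $\FF_Q$ are classified by translation.
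\end{definition}

A slow point is in fact slow at every small scale:

\begin{lemma}\label{dichotomy}
If $0$ is slow, then $e(r)\geq r^{2-\delta}$ and $e(r/2)\geq2^{\delta-2}e(r)$ for all small dyadic $r.$
\end{lemma}

\pf Let $\eps^2=e(2^7r)+r^{2-\delta}.$ We first show that, if $r$ and $\eps$ are small,
\begin{equation}\label{convex}
\lambda e(2r)+\lambda^{-1}e(r/2)\geq2e(r)-C\eps^{2+\delta/4}\qquad\text{for }\tfrac14\leq\lambda\leq1.
\end{equation}
Apply Lemma \ref{approx} with $L$ the optimal plane at scale $2^7r.$ For $s\in[\frac12,2],$ the optimal plane at scale $sr$ is within $C\eps$ of $L.$ Part (a) therefore gives
$$e(sr)=s^{-m-2}\int\psi(z/s)\,|f-l_s|^2+O(\eps^{2+\gamma}).$$
Here $l_s$ is the linear map minimizing the integral, with matrix $c_ms^{-m-2}\int\psi(z/s)\,\bar f\otimes z.$

Since $r\leq\eps^{1+\delta/2},$ the error in \eqref{dirmin} is at most $C\eps^{2+\delta/2}.$ Testing with $f\pm\eps^{1+\delta/4}\zeta,$ for a fixed $\zeta\in C^2_c(B^m_3;\R^2),$ gives $|\int\bar f\cdot\Delta\zeta|\leq C\eps^{1+\delta/4}.$ The function $s^{-m-2}\psi(z/s)z_i-\psi(z)z_i$ is a derivative of the radial function $\phi(z)-s^{-m}\phi(z/s),$ which has integral zero. So it is the Laplacian of a function supported in $\overline{B^m_2}.$ Hence $|l_s-l_1|\leq C\eps^{1+\delta/4}.$

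Now use the notation of \eqref{weiss} with $u=f-l_1,$ $b=0$ and $\lambda=2^{2-2\kappa}.$ We have shown that $H(u_s)=s^{2-2\kappa}e(sr)+O(\eps^{2+\delta/4}).$ Adding $l_1$ to the outer and inner variations of $u$ gives admissible functions, and does not affect the change in energy. Taking the parameter of these variations to be $\pm\eps^{\delta/4}$ in \eqref{dirmin} gives $|I(u_s)|+|O(u_s)|\leq C\eps^{2+\delta/4}.$ Then \eqref{weiss} implies $H(u_2)+H(u_{1/2})\geq2H(u_1)-C\eps^{2+\delta/4},$ which is \eqref{convex}.

Put $e_j=e(2^{-j}),$ $\tau_j=e_{j+1}/e_j,$ $a_1=2^{2\delta-2}$ and $a_2=2^{\delta-2}.$ Fix a small $\eta>0.$ Blow-up limits are cones, so $e_{j+1}-e_j\to0.$ Thus for large $j,$ $\tau_j<a_1$ implies $e_j<\eta.$ As $0$ is slow, there are arbitrarily large $J$ at which $e_j/a_1^j$ exceeds $1$ and all its previous values. Fix one; then $\tau_{J-1}\geq a_1.$ It suffices to show that $\tau_j\geq a_2$ for all $j\geq J.$

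Let $j^*$ be the first index where this fails. Then $e_{j-7}+a_2^j\leq Ce_j$ for $J\leq j\leq j^*,$ with $C$ independent of $\eta$ and $J.$ Let $i\geq J-1$ be the last index before $j^*$ with $\tau_i\geq a_1.$ For $i<j\leq j^*$ we have $e_j\leq\eta a_1^{j-i-1}.$ So \eqref{convex} applies, and with $\lambda=\min\{\tau_{j-1},a_1\}$ it gives
$$\tau_j\geq\min\{\tau_{j-1},a_1\}-Ce_j^{\delta/8}.$$
Summing, $\tau_{j^*}\geq a_1-C\eta^{\delta/8}.$ This exceeds $a_2$ for small $\eta,$ a contradiction. $\square$

\begin{theorem}\label{slow}
The set of points of $\spt\Sigma$ which are not fast points of any $\FF_Q$ has Hausdorff dimension at most $m-2.$
\end{theorem}

\pf Otherwise, by \eqref{strat}, we may assume that $0$ is slow and is a $d$-thick point of $\FF_Q,$ with radii $r_k,$ for some $d>m-2.$ A subsequence of $\Sigma_{r_k}$ converges to a cone of density $Q.$ By upper semicontinuity, its points of density $Q$ have positive $\HH^d$ measure. These points form the spine, so the cone is a plane. Hence $\eps_k^2=e(2^7r_k)+r_k^{2-\delta}\to0.$

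Let $f_k$ be given by Lemma \ref{approx}, over the optimal planes at scale $2^7r_k.$ By \eqref{dirmin} and Lemma \ref{compact}, $f_k/\eps_k$ subconverges in $L^2$ to a Dirichlet minimizer $u$ in $B_1^m.$ By Lemma \ref{approx}(c), we can apply Lemma \ref{persist} to $|\mathring f_k|/\eps_k,$ with $t=2\eps_k^{\gamma/m}.$ So $\mathring u$ vanishes on a set of positive $\HH^d$ measure. Lemma \ref{zeroset} with $b=0$ gives $\mathring u=0.$ Thus $u=Q\cur{\bar u}$ with $\bar u$ harmonic, and $\bar u(0)=0$ by Lemma \ref{approx}(c) with $p=0.$

Comparing with the graph of $\eps_kD\bar u(0)$ gives $\limsup_ke(sr_k)/\eps_k^2\leq Cs^2$ for small $s.$ But Lemma \ref{dichotomy} gives $e(sr_k)\geq cs^{2-\delta}\eps_k^2$ for dyadic $s.$ This is impossible for $s$ small. $\square$

\section{Fast Points}

In this section $0\in\FF_Q$ is fast.

\begin{lemma}\label{fastflat}
$\Sigma$ is $(1-\delta)$-flat at $0.$
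\end{lemma}

\pf The optimal planes at scales $r$ and $r/2$ differ by at most $Ce(r)^{1/2}.$ So they converge at the rate $r^{1-\delta}$ to a plane, which we take to be $L.$ Lemma \ref{approx} then applies with $\eps=r^{1-\delta},$ and its height bound is (a) of Definition \ref{flat}. For $p,s$ as in (b), the tilt inequality (22.2 of \cite{S83}) gives
$$\int_{B_s(p)}|T_x\Sigma-L|^2\,d\mu_\Sigma\leq Cs^m\big((r^{2-\delta}/s)^2+s^2\big).$$
Since $s\leq r^{2-\delta}/s,$ Cauchy--Schwarz gives (b). $\square$

Theorem \ref{unique} thus applies at every fast point. The next lemma computes the effect of the film on the thread.

\begin{lemma}\label{film}
Suppose the tangent cone of $T$ at $0$ is $\sum_{k=1}^Q\cur{P_{v_k}},$ and put $v=(v_1,\dots,v_Q).$ Let $f$ be given by Lemma \ref{approx} with $\eps=r^{1-\delta}.$ Then for $r$ small and every admissible $g,$
$$J_{rv}(f)\leq J_{rv}(g)+Cr^{2+\gamma/2}.$$
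\end{lemma}

\pf We construct a compactly supported modification $S$ of $T_r$ with
\begin{equation}\label{filmcost}
\partial S=\Sigma_r+\G_g-\G_f,\qquad\M(S)-\M(T_r)\leq\int\big(\Psi_v(f)-\Psi_v(g)\big)+Cr^{21/20}.
\end{equation}
This suffices. Indeed, after rescaling, \eqref{min} reads $r\M(T_r)\leq r\M(S)+\ell+\Lambda r^m\ell^2.$ Here $\ell$ is bounded above by \eqref{threadcost}, and $\ell\geq-C\eps^2$ by projection onto $L.$ Moreover $\eps^{2+\gamma}+r^{41/20}\leq2r^{2+\gamma/2}.$

Let $h=r^{2/3},$ and let $T^h$ be the part of $T_r$ in $B^m_4\times B^2_h.$ By \eqref{mono}, $\M(T^h)\leq Ch.$ By Lemma \ref{book}, over $B_4^m$ we have
$$\partial T^h=\Sigma_r-\sum_k\G_{F_k},$$
with smooth maps $F_k:B_4^m\to\partial B^2_h$ satisfying
$$|F_k/h-v_k|+|DF_k|\leq C(\eps/h)^{9/10}\leq r^{1/4}.$$
Since $\eps^2/h+\eps r^{1/4}\leq r^{6/5},$
\begin{equation}\label{length}
|F_k-a|=h-a\cdot v_k+O(r^{6/5})\qquad\text{for }|a|\leq C\eps.
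\end{equation}

\emph{Lower bound for the film.} For almost every $z\in K,$ the slice of $T^h$ over $z$ is an integral $1$-current with boundary $\pm(\sum\cur{F_k(z)}-\sum\cur{f_i(z)}).$ Its mass is at least $\min_\sigma\sum_k|F_k-f_{\sigma(k)}|.$ By \eqref{length} and the bound on $|B^m_4\setminus K|,$ for every $t\leq4$
\begin{equation}\label{lower}
\M(T^h\res\{|z|<t\})\geq\int_{B^m_t}(Qh-\Psi_v(f))-Cr^{6/5}.
\end{equation}

\emph{A film for the new thread.} Cover $B^m_{7/2}$ by a grid of cubes $A$ of side $s=r^{1/10}.$ By the Poincar\'e inequality, $g$ takes a value $a^A$ on $A$ with $\int_A\GG(g,a^A)\leq Cs\int_A|Dg|.$ Label it so that $\sum_ka^A_k\cdot v_k=\Psi_v(a^A).$ Take $\zeta_A\in C_c^\infty(A;[0,1])$ equal to $1$ outside a fraction $Cs$ of $A,$ with $|D\zeta_A|\leq Cs^{-2}.$ The single-valued functions $\tilde g_k=\sum_A\zeta_Aa_k^A$ and $\tilde g=\sum_k\cur{\tilde g_k}$ satisfy
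$$|\tilde g_k|\leq C\eps,\qquad|D\tilde g_k|\leq r^{1/4},\qquad\int_{B^m_{7/2}}\GG(g,\tilde g)\leq Cs\eps\leq Cr^{21/20}.$$
Over $B^m_{7/2},$ let $S'$ be the sum of the following three currents:
\begin{itemize}
\item the ruled hypersurfaces $(z,(1-\tau)\tilde g_k(z)+\tau F_k(z)),$ $0\leq\tau\leq1,$ whose area elements are at most $|F_k-\tilde g_k|(1+Cr^{1/2})$;
\item the homotopy \eqref{homotopy} from $\tilde g$ to $g,$ of mass at most $Cr^{21/20}$;
\item the current swept out by $\Sigma_r-\G_f$ under $(z,\tau w).$ It has mass at most $C\eps^3.$ Its boundary is $\Sigma_r-\G_f,$ because this cycle projects to zero on $L.$
\end{itemize}
Then $\partial(S'-T^h)=\G_g-\G_f$ over $B^m_{7/2}.$ By \eqref{length} and $hr^{1/2}=r^{7/6},$ for $t\leq7/2$
\begin{equation}\label{upper}
\M(S'\res\{|z|<t\})\leq\int_{B^m_t}(Qh-\Psi_v(g))+Cr^{21/20}.
\end{equation}

\emph{Gluing.} Choose $t\in(3,\frac72)$ so that the slice $Y$ of $S'-T^h$ at $|z|=t$ has mass at most $Ch.$ It is an $m$-dimensional cycle in $\partial B^m_t\times\overline{B^2_h},$ and it projects to zero on the $(m-1)$-dimensional sphere $\partial B^m_t.$ Contracting $w$ to $0$ gives $Y=\partial Y'$ with $\M(Y')\leq Ch^2=Cr^{4/3}.$ Let
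$$S=T_r+(S'-T^h)\res\{|z|<t\}-Y'.$$
Then \eqref{lower} and \eqref{upper} give \eqref{filmcost}. $\square$

\begin{theorem}\label{fast}
The set of fast points at which the tangent cone of $T$ is an open book with at least two different pages has Hausdorff dimension at most $m-2.$
\end{theorem}

\pf Otherwise we may assume that $0$ is such a point and is a $d$-thick point of $\FF_Q,$ with radii $r_k,$ for some $d>m-2.$ Put $b_k=v_k-\frac1Q\sum_iv_i.$ Then $b\neq0$ and $\sum b_k=0.$ For dyadic $r$ let $u^r=\mathring f/r,$ with $f$ as in Lemma \ref{film}. We have $\Psi_v(a)=\bar a\cdot\sum v_k+\Psi_b(a).$ So Lemma \ref{film} gives
\begin{equation}\label{almost}
J_b(u^r)\leq J_b(\tilde u)+Cr^{\gamma/2}
\end{equation}
whenever $\bar f+r\mathring{\tilde u}$ is admissible.

Use the notation of \eqref{weiss} with $\kappa=2.$ We have $\sup|u^r|^2+\int|Du^r|^2\leq Cr^{-2\delta}.$ Apply \eqref{almost} to the outer and inner variations with parameter $\pm r^{\gamma/4+\delta}.$ For $s\in[\frac12,1]$ this gives
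$$|I((u^r)_s)|+|O((u^r)_s)|\leq Cr^{\gamma/4-\delta}\leq Cr^\delta.$$
Hence $W((u^r)_{1/2})\leq W(u^r)+Cr^\delta.$ The functions $(u^r)_{1/2}$ and $u^{r/2}$ describe the same current, so they agree on $B^m_1$ outside a set of measure $C\eps^{2+\gamma}.$ They and their gradients are bounded by $C/r.$ Their values of $W$ thus differ by at most $Cr^{\gamma/2}.$ Summing over dyadic scales shows that $W(u^r)$ is bounded above.

Let $A_k^2=1+H(u^{r_k}).$ By Lemma \ref{normalize}, $(u^{r_k}/A_k,b/A_k)$ subconverges to a pair $(u,b')\neq(0,0),$ with $u$ average-free. Put $\eps_k=r_k^{1-\delta}.$ Since $r_kA_k\leq C\eps_k,$ the competitors in Lemma \ref{compact}, multiplied by $A_k,$ are allowed in \eqref{almost}. So $u$ minimizes $J_{b'}.$

By Lemma \ref{approx}(c), about each rescaled point of $\FF_Q$ in $B_{1/4},$ the mean of $|u^{r_k}|$ over the annulus of radii $\eps_k^{\gamma/m}$ and $2\eps_k^{\gamma/m}$ is at most $C\eps_k^{1+\gamma/(2m)}/r_k.$ This tends to zero by the choice of $\delta.$ By Lemma \ref{persist}, $u$ vanishes on a set of positive $\HH^d$ measure. This contradicts Lemma \ref{zeroset}. $\square$

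\section{Partial Regularity of the Thread}

For $j\geq1$ define the \emph{layer} $T^j=\vec T\,\HH^n\res\{\Theta_T\geq j\}.$ It has multiplicity one, and $T=\sum_jT^j$ with $\mu_T=\sum_j\mu_{T^j}.$

\begin{lemma}\label{layers}
If $T\in\Thr(U),$ then $\mu_{\partial T}=\sum_j\mu_{\partial T^j},$ and $T^j\in\Thr(U)$ for each $j.$
\end{lemma}

\pf Away from $\spt\Sigma,$ the multiplicity of $T$ is locally constant on the regular set, and the singular set is $\HH^{n-1}$-null. So the flat chain $\partial T^j$ is supported in $\spt\Sigma$ (4.1.20 of \cite{F69}). At a fast point, Theorem \ref{unique} shows that the blow-ups of $T^j$ converge, together with their mass measures. The limit is the sum of those pages of $\C$ which have multiplicity at least $j,$ each counted once and oriented as in $\C.$

We check that $\partial T^j$ has locally finite mass. Fix a compact $U'\subset U$ and $\eta>0.$ At fast points $x\in U'$ we have $\mu_{T^j}(B_{2s}(x))\leq Cs^n$ for all sufficiently small $s.$ Here $C$ is independent of $x,$ because there are at most $\max\{Q,2\}$ pages and $Q$ is bounded on $U'.$ By Vitali's lemma and the lower bound for $\mu_\Sigma,$ we can cover these points by such balls $B_{s_i}(x_i)$ with $s_i<\eta$ and $\sum s_i^m\leq C.$

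At every point of $U',$ (F3) and the monotonicity formula give $\mu_T(B_{2s}(x))\leq Cs^n\log(1/s).$ By Theorem \ref{slow}, the remaining points of $\spt\Sigma\cap U'$ can be covered by balls with $s_i<\eta$ and $\sum s_i^m\log(1/s_i)\leq1.$

Pass to a finite subcover of $\spt\Sigma\cap U'.$ Let $\chi$ be the minimum of cutoff functions which vanish on $B_{s_i}(x_i)$ and equal $1$ outside $B_{2s_i}(x_i).$ Then $\int|D\chi|\,d\mu_{T^j}\leq C$ and $\mu_{T^j}(\{\chi\neq1\})\leq C\eta.$ For a form $\omega$ supported in $U'$ we have $\partial T^j(\chi\omega)=0,$ and so $|T^j(\chi\,d\omega)|\leq C\sup|\omega|.$ Letting $\eta\to0$ gives the mass bound.

By boundary rectifiability, $\partial T^j=\vartheta_j\vec\Sigma\,\HH^m\res\spt\Sigma$ with $\vartheta_j$ integer-valued. Almost every point of $\spt\Sigma$ is fast, and we can read off $\vartheta_j$ from the blow-up. For an open book, $\vartheta_j$ is the number of pages of multiplicity at least $j.$ For a two-sided cone, $\vartheta_j$ is $1$ if $q<j\leq Q+q,$ and $0$ otherwise. In both cases $\vartheta_j\geq0$ and $\sum_j\vartheta_j=Q.$ This proves the first claim.

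Given a competitor $S$ for $T^j,$ use $S+(T-T^j)$ in \eqref{min}. By the first claim, the corresponding $\ell$ lies between $-\M(\partial T)$ and $\M(\partial S)-\M(\partial T^j).$ Since $\ell+\Lambda\ell^2$ is increasing there, $T^j$ satisfies \eqref{min}. $\square$

\begin{theorem}\label{main}
Let $n\geq3$ and $T\in\Thr(U).$ There is a relatively closed set $\mathcal S\subset\spt\partial T,$ of Hausdorff dimension at most $n-3,$ so that near each point of $\spt\partial T\setminus\mathcal S$:
\begin{enumerate}
\item[(1)] $\partial T$ is an integer multiple of a smooth embedded submanifold;
\item[(2)] $\spt T$ is either a smooth hypersurface-with-boundary bounded by this submanifold, or a smooth hypersurface containing it.
\end{enumerate}
\end{theorem}

\pf Let $\mathcal S$ be the set of points having no neighborhood in which (1) and (2) hold. It is relatively closed.

By Lemma \ref{layers}, the results of \S4 and \S5 apply to each $T^j.$ Consider a fast point of $\partial T^j$ of density $Q.$ Since $T^j$ has multiplicity one, Theorem \ref{unique}(b) shows that every page of its tangent cone has multiplicity one. So the cone is an open book with $Q$ different pages. By Theorems \ref{slow} and \ref{fast}, the set $\mathcal S'=\bigcup_j\{\Theta_{\partial T^j}>1\}$ has dimension at most $m-2=n-3.$ We show that $\mathcal S\subset\mathcal S'.$

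Let $x\in\spt\partial T\setminus\mathcal S'.$ By Lemma \ref{layers} and the uniform lower density bound, only finitely many $\spt\partial T^j$ meet a small ball about $x.$ Shrink the ball so that each of these contains $x.$ For such $j,$ Allard's theorem shows that $\partial T^j=\cur{\Gamma_j}$ near $x,$ with $\Gamma_j$ of class $C^{1,\alpha}.$ By (F5) and multiplicity one, $T^j=\cur{M_j}$ for a $C^{1,\alpha}$ hypersurface $M_j$ with boundary $\Gamma_j.$

By \eqref{min}, the first variation of $\M(T^j)+\M(\partial T^j)$ vanishes. So the mean curvature vector of $\Gamma_j$ is the outer unit conormal of $M_j.$ Schauder estimates, applied alternately to $\Gamma_j$ and $M_j,$ show that both are smooth.

Let $j<k$ be two such indices. Then $\overline{M_k}\subset\overline{M_j}.$ In a smooth extension of $M_j,$ the hypersurface $\Gamma_k$ lies on one side of $\Gamma_j$ and touches it at $x,$ where their conormals agree. Both have mean curvature $1$ with respect to these conormals. By the strong maximum principle they coincide near $x.$ This proves (1).

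If $x\in\spt\partial T^1,$ then $\spt T=\overline{M_1}$ near $x.$ If not, the first alternative of (F5) is impossible for $T,$ so the second holds. This proves (2). $\square$

\begin{theorem}\label{applications}
Let $n\geq3$ and $V=\R^{n+1}\setminus\spt\Gamma.$ The conclusion of Theorem \ref{main} holds in $V$ in each of the following cases.
\begin{enumerate}
\item[(a)] $T$ solves the $c$-Plateau problem.
\item[(b)] $T$ solves the thread problem, and $\Sigma=\partial T-\Gamma$ is not stationary in $V.$
\item[(c)] $\Gamma$ has compact support, $T$ has least mass among compactly supported integral currents $S$ with $\M(\partial S-\Gamma)=l,$ and $l$ lies outside a Lebesgue null set depending only on $\Gamma.$
\end{enumerate}
\end{theorem}

\pf For (a) and (b) we show that every $x\in\spt\Sigma\cap V,$ with at most one exception, is the center of a ball $U\subset V$ in which
\begin{equation}\label{lagrange}
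\M(T)\leq\M(S)+\lambda\ell+\Lambda\ell^2\qquad\text{whenever }|\ell|\leq\ell_0,
\end{equation}
for some $\lambda,\Lambda,\ell_0>0.$ A dilation then makes $\lambda=1.$ Shrink $U$ until $\M(T)+\M(\partial T)\leq\ell_0$ and $\Lambda\M(\partial T)\leq\frac14$ in $U.$ Then $\ell\geq-\ell_0$ always, and \eqref{min} is trivial for $\ell>\ell_0.$ So $T\in\Thr(U),$ and Theorem \ref{main} applies. One exceptional point is harmless because $n\geq3.$

In case (a), \eqref{lagrange} is the Taylor expansion of $c(\M_U(\partial T)+\ell)^{n/(n-1)}.$

In case (b), unless the support of the first variation of $\Sigma$ in $V$ is $\{x\},$ there is $X\in C_c^\infty(V\setminus\{x\};\R^{n+1})$ with $\delta\Sigma(X)\neq0.$ Take $U$ disjoint from $\spt X.$ A small change $\ell$ in the mass of the thread inside $U$ can be cancelled by flowing along $X.$ The masses of film and thread depend smoothly on the flow time, so \eqref{lagrange} holds with $\lambda=-\delta T(X)/\delta\Sigma(X).$

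To see that $\lambda>0,$ take a point of $U$ where $T$ has finite positive density and $\mu_\Sigma(B_s)=o(s^n)$ for the balls centered there. This holds $\mu_T$-almost everywhere. Remove such a ball from $T.$ For suitable small $s$ we have $-o(s^n)\leq\ell\leq Cs^{n-1}.$ If $\lambda\leq0,$ then \eqref{lagrange} gives $cs^n\leq o(s^n)+Cs^{2n-2},$ which is false for $n\geq3.$

In case (c), let $A(l)$ be the infimum of the mass. Many small discs can have any given total boundary mass with arbitrarily small total area. So $A$ is non-increasing, and hence differentiable almost everywhere on the half-line where it is finite. Suppose $\Sigma$ is stationary and non-zero in $V.$ By Allard's theorem it is a multiple of a smooth submanifold in some ball. By (F5), we can split off from $T$ in a smaller ball one hypersurface bounded by this submanifold, with masses and boundary masses adding. Deform this hypersurface alone for a time $t,$ moving its boundary inward. This gives $A(l+Ct^2)\leq A(l)-ct,$ so $A$ is not differentiable at $l.$ At points of differentiability, therefore, either $\Sigma$ vanishes in $V$ or (b) applies. $\square$

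\appendix
\section{Appendix}

The hypersurface $w=\rho e^{i\theta(z,\rho)}$ has area element $\sqrt{1+\rho^2|D\theta|^2}.$ So it is minimal exactly when
\begin{equation}\label{angleeq}
\dv\Big(\rho^2D\theta\big/\sqrt{1+\rho^2|D\theta|^2}\Big)=0.
\end{equation}
We give the half-space $\{\rho>0\}$ its hyperbolic metric.

\begin{lemma}\label{angle}
There are $\eps_0,C>0,$ depending on $n,$ with the following property. If $\theta$ is a smooth solution of \eqref{angleeq} with $\rho|D\theta|\leq\eps_0$ on a closed hyperbolic ball of radius $d,$ then $\rho|D\theta|\leq Ce^{-9d/10}$ at its center.
\end{lemma}

\pf Let $a=9/10.$ If the lemma fails, there are solutions with $g_k=\rho|D\theta_k|\leq1/k$ and $\max g_ke^{ad_k}\geq k,$ where $d_k$ is the distance to the boundary of the ball. Translations in $z$ and dilations preserve the problem. So we may assume that the maximum is at $x_0=(0,1),$ and then $d_k(x_0)\to\infty.$ The functions $\varphi_k=(\theta_k-\theta_k(x_0))/g_k(x_0)$ satisfy $\rho|D\varphi_k|\leq e^{a\dist(\cdot,x_0)}.$ By interior estimates they subconverge in $C^1_{loc}$ to a solution of $\dv(\rho^2D\varphi)=0,$ with
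$$|D\varphi(x_0)|=1,\qquad|\varphi|\leq C\big((1+|z|^2+\rho^2)/\rho\big)^a.$$
The function $\varphi(z,|y|),$ $y\in\R^3,$ is harmonic for $y\neq0.$ It is locally $o(1/|y|),$ so it is harmonic on $\R^{m+3}.$ The mean of its absolute value over the ball of radius $R$ is $O(R^a).$ Hence it is constant, a contradiction. $\square$

In the rest of the appendix $m\geq2,$ balls lie in $\R^m,$ and $\sum b_k=0.$ Then $\Psi_b(a)=\Psi_b(\mathring a),$ and averaging over permutations shows that $\Psi_b\geq0.$ A \emph{minimizer} of $J_b$ is a function in $W^{1,2}_{loc}$ which minimizes with respect to compactly supported changes.

Fix $\kappa\in[1,2],$ with $\kappa=2$ unless $b=0.$ Put $u_s(z)=s^{-\kappa}u(sz)$ and $u'=z\cdot Du.$ Summing over the sheets of $u,$ define
$$\begin{aligned}
H(u)&=\int\psi|u|^2,\qquad W(u)=\int\phi\,(|Du|^2-2\Psi_b(u))-\kappa H(u),\\
O(u)&=\int\phi\,(|Du|^2-\Psi_b(u))-\psi\,u\cdot u',\\
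I(u)&=\int\phi|Du|^2-\psi|u'|^2-\big(\tfrac12|Du|^2-\Psi_b(u)\big)\dv(\phi z).
\end{aligned}$$
Here $O$ and $I$ are the derivatives at $t=0$ of $J_b$ along the \emph{outer variation} $(1+t\phi)u$ and the \emph{inner variation} $u(z+t\phi z).$ In both cases the remainder is at most $Ct^2\int_{B_1}(|Du|^2+|u|^2+\Psi_b(u)).$ Changing variables and differentiating the weights gives, for any $u\in W^{1,2},$
\begin{equation}\label{weiss}
\begin{aligned}
s\frac d{ds}W(u_s)&=2\int\psi\,|u_s'-\kappa u_s|^2+2I(u_s)-2\kappa O(u_s),\\
s\frac d{ds}H(u_s)&=2W(u_s)+2\int\phi\,\Psi_b(u_s)-2O(u_s).
\end{aligned}
\end{equation}

\begin{lemma}\label{normalize}
Let $b\neq0,$ and let $u_k\in W^{1,2}(B_1;\mathcal A_Q)$ satisfy $W(u_k)\leq C.$ Put $A_k^2=1+H(u_k).$ Then $u_k/A_k$ is bounded in $W^{1,2}_{loc}(B_1).$ Along a subsequence $u_k/A_k\to u$ in $L^2_{loc}$ and $b/A_k\to b',$ with $(u,b')\neq(0,0).$
\end{lemma}

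\pf The bound on $W$ gives $\int\phi|Du_k|^2\leq CA_k^2,$ and hence the convergence. If $b'=0,$ then $H(u_k/A_k)\to1.$ The identity $\int|u_k|^2\dv(\psi z)=-2\int\psi\,u_k\cdot u_k'$ gives
$$5\int_{B_1}(1-|z|^2)^2|u_k|^2\leq(m+6)H(u_k)+8\int\phi|Du_k|^2\leq CA_k^2.$$
So no part of $H(u_k/A_k)$ concentrates at $\partial B_1,$ and $H(u)=1.$ $\square$

\begin{lemma}\label{compact}
Let $u_k$ be bounded in $W^{1,2}_{loc}(B_1;\mathcal A_Q),$ with $u_k\to u$ in $L^2_{loc},$ and let $b^k\to b.$ Suppose that for each Lipschitz $v$ and each $\chi\in C_c^\infty(B_1;[0,1]),$
$$J_{b^k}(u_k)\leq J_{b^k}([v,u_k]_\chi)+o(1),$$
the integrals being over $\spt\chi.$ Then $u$ minimizes $J_b.$
\end{lemma}

\pf Let $\tilde u=u$ outside $B_t,$ and fix $t<t'<1.$ Divide $B_{t'}\setminus B_t$ into $N$ annuli. Along a subsequence, one of them, $A,$ satisfies $\int_A(|Du_k|^2+|Du|^2)\leq C/N.$ Let $\chi$ pass from $1$ to $0$ across $A.$ Choose a Lipschitz $v$ with $\GG(v,\tilde u)$ and $|Dv|-|D\tilde u|$ small in $L^2(B_{t'})$ (Proposition 4.4 of \cite{DS11}). We have
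$$\int_A|D[v,u_k]_\chi|^2\leq C\int_A(|Du_k|^2+|Dv|^2)+C_N\int_A\GG(u_k,v)^2.$$
Let $k\to\infty,$ then $v\to\tilde u,$ and then $N\to\infty.$ Lower semicontinuity of the energy gives $J_b(u)\leq J_b(\tilde u)$ on $B_t.$ $\square$

For a function $\varphi\geq0,$ let $Z(\varphi)$ be the set of $p$ for which the mean of $\varphi$ over $B_s(p)$ tends to $0$ with $s.$ When we speak of the set where $u$ vanishes, we mean $Z(|u|).$

\begin{lemma}\label{persist}
Let $d>m-2$ and $\eta_k\to0.$ Let $\varphi_k\geq0$ be bounded in $W^{1,2}(B_{3/4})$ and converge to $\varphi$ in $L^2.$ Let $Z_k\subset B_{1/4}\times\R^2$ satisfy $\HH^d_\infty(Z_k)\geq c>0.$ Suppose that for each $p=(p',p'')\in Z_k$ there is $t=t(p)>0,$ with $|p''|\leq t\leq\eta_k,$ so that the mean of $\varphi_k$ over $B_t(p')\setminus B_{t/2}(p')$ is at most $\eta_k.$ Then $\HH^d(Z(\varphi))>0.$
\end{lemma}

\pf Discard those $p\in Z_k$ with $\int_{B_s(p')}|D\varphi_k|^2>Ks^d$ for some $s\in[t(p),\frac12).$ By Vitali's lemma in $\R^m,$ and since $|p''|\leq s,$ the discarded set has $\HH^d_\infty$ measure at most $C/K.$ Fix $K$ so that this is at most $c/2.$ For the remaining points, the Poincar\'e inequality on dyadic scales shows that the mean of $\varphi_k$ over $B_s(p')$ is at most $\eta_k+Cs^{(d-m+2)/2}$ for $\eta_k\leq s<\frac12.$ The closures of the remaining sets subconverge in Hausdorff distance to a compact set. This set lies in $Z(\varphi)\times\{0\},$ and its $\HH^d_\infty$ measure is at least $c/2.$ $\square$

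\begin{lemma}\label{zeroset}
Let $u$ be an average-free minimizer of $J_b$ in a ball, with $(u,b)\neq(0,0).$ Then $\dim Z(|u|)\leq m-2.$
\end{lemma}

\pf For $b=0$ this is Almgren's theorem on Dirichlet minimizers (Proposition 3.22 of \cite{DS11}). Let $b\neq0,$ and suppose $\HH^d(Z(|u|))>0$ with $d>m-2.$ Take a $d$-thick point $p$ of $Z(|u|),$ with radii $r_k,$ and let $u_s(z)=s^{-2}u(p+sz).$ By \eqref{weiss}, $W(u_s)$ is non-decreasing in $s.$ Apply Lemmas \ref{normalize}, \ref{compact} and \ref{persist} to $u_{r_k}.$ We obtain an average-free minimizer $\hat u$ of $J_{b'}$ with $(\hat u,b')\neq(0,0)$ and $\HH^d(Z(|\hat u|))>0.$ By the first case, $b'\neq0.$

So $H(u_{r_k})$ is bounded along the subsequence, and $W(u_s)$ has a finite limit as $s\to0.$ By \eqref{weiss}, $\int_0^{r_k}\int\psi|u_s'-2u_s|^2\,ds/s\to0.$ Hence $\hat u$ is homogeneous of degree two, and it extends to a minimizer on $\R^m.$

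We now repeat this step. If $u$ is already homogeneous and invariant along a subspace of dimension at most $m-2,$ we can choose $p$ outside that subspace. Then $\hat u$ is also invariant along $p.$ After finitely many steps we reach a minimizer of some $J_b,$ $b\neq0,$ of the form $u=z_1^2a^\pm$ on $\{\pm z_1>0\},$ with $a^\pm\in\mathcal A_Q.$

The variations $(1+t\zeta)u$ give $\frac12\Delta|u|^2=|Du|^2-\Psi_b(u).$ This says that $6|a^\pm|^2=4|a^\pm|^2-\Psi_b(a^\pm),$ and so $u=0.$ But zero is not a minimizer. Indeed, for a non-zero cutoff function $\zeta\geq0$ and small $t>0,$
$$J_b\Big(\sum_k\cur{t\zeta b_k}\Big)=O(t^2)-t\sum_k|b_k|^2\int\zeta<0.\quad\square$$

\end{document}
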